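\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}[.]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ca}{\mathfrak{C}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\gen}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\FSym}{FSym}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\seg}{seg}

\title{Subgroup Membership in Thompson's group $T$ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
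\maketitle

\begin{abstract}
\emph{Thompson's group $T$} is the finitely presented simple group of dyadic piecewise linear homeomorphisms of the circle. We prove that Subgroup Membership is undecidable in $T$, already for one fixed finitely generated subgroup. The usual source of such subgroups, a direct product of two non-abelian free groups, does not embed in $T$. Instead, we use finitely many contractions to copy finitely many local homeomorphisms to all scales, where they carry out the rewriting rules of an arbitrary finite presentation. The same method shows that the conjugacy and isomorphism problems for finitely generated subgroups of $T$ are undecidable, that it is undecidable whether a finite set generates Thompson's group $V$, and that membership in a product of two finitely generated subgroups is undecidable in Thompson's group $F$.
\end{abstract}

\section{Introduction and main results}

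\paragraph{Membership problems in infinite groups.}
Fix a finitely generated group $G$, and let subgroups be given by finite generating sets. We consider three decision problems. \emph{Generation} asks whether a subgroup $H$ is all of $G$. \emph{Subgroup Membership} asks whether an element $g$ lies in $H$. \emph{Coset Intersection} asks whether $H_1\cap gH_2\neq\emptyset$, that is, whether $g\in H_1H_2$. Each of these problems reduces to the next one.

Mikhailova~\cite{Mik} proved that Subgroup Membership is undecidable in the direct product of two non-abelian free groups, and many later undecidability results work by embedding this product. Algorithms are known for several groups that do not contain it, such as the wreath products of a finite group with a virtually free group~\cite{LSZ} or with $\Z^n$~\cite{Dong}. We refer to~\cite{Loh} for a survey, and to~\cite{DongCoset} for Coset Intersection.

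\paragraph{Infinite permutation groups.}
Bodart and Dong~\cite{BD} recently proved that Subgroup Membership is decidable in the lampshuffler $\FSym(\Z)\rtimes\Z$. They study the group generated by the conjugates of finitely many local permutations under one shift. Although this group is usually not finitely generated, its orbits and blocks can be computed, and their algorithm is built on this fact.

The lampshuffler embeds in Thompson's group $V$~\cite{Rov}, and one would like to know how far decidability extends among permutation groups of this kind. The central cases are Thompson's groups $F\le T\le V$ themselves~\cite{CFP}, which act on the interval, the circle and the Cantor set. Subgroup Membership is undecidable in $V$, because $V$ contains Mikhailova's product; see Birget~\cite[Proposition~5.2]{Bir}. Neither $F$ nor $T$ contains this product (Remark~\ref{rem:noproduct}). In 1999, Guba and Sapir~\cite{GS99} asked whether $F$ has a finitely generated subgroup with undecidable membership problem. To our knowledge, the question has remained open for both $F$ and $T$. In the positive direction, Golan~\cite{Gol} proved that Generation is decidable in $F$. For $V$, a generation criterion is given in~\cite{BDHH}.

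\paragraph{Main results.}
We answer the question for $T$.

\begin{theorem}\label{thm:T}
Thompson's group $T$ has a finitely generated subgroup in which membership is undecidable.
\end{theorem}

Since $T$ has decidable word problem, the distortion of this subgroup has no computable upper bound. The construction also settles two of Dehn's problems for subgroups of $T$.

\begin{theorem}\label{thm:dehn}
\leavevmode
\begin{enumerate}[nosep,label={\normalfont(\roman*)}]
\item $T$ has a finitely generated subgroup with undecidable conjugacy problem.
\item $T$ has a finitely generated subgroup $H$ such that it is undecidable, given $g\in T$, whether $\gen{H,g}$ is isomorphic to $H$.
\end{enumerate}
\end{theorem}

We then apply the method to the other two groups. For $F$, we show that the problem just above Subgroup Membership is undecidable. For $V$, we show that the analogue of Golan's theorem fails.

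\begin{theorem}\label{thm:F}
Thompson's group $F$ has finitely generated subgroups $H_1,H_2$ such that membership in $H_1H_2$ is undecidable.
\end{theorem}

\begin{theorem}\label{thm:V}
It is undecidable whether a given finite subset of Thompson's group $V$ generates $V$. It is also undecidable whether it generates a simple group.
\end{theorem}

The table shows the resulting picture. We do not settle Subgroup Membership in $F$; Remark~\ref{rem:F} explains why our proof of Theorem~\ref{thm:T} needs the circle.

\begin{center}\small
\begin{tabular}{l|ccc}
 & $F$ & $T$ & $V$\\ \hline
Generation & decidable~\cite{Gol} & open & \textbf{undecidable} (\ref{thm:V})\\
Subgroup Membership & open & \textbf{undecidable} (\ref{thm:T}) & undecidable~\cite{Bir}\\
Coset Intersection & \textbf{undecidable} (\ref{thm:F}) & \textbf{undecidable} (\ref{thm:T}) & undecidable~\cite{Bir}
\end{tabular}
\end{center}

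\paragraph{Related work.}
The closest earlier work is that of Golan and Sapir~\cite{GoS}. They encode a group with undecidable word problem in a finite tree rewriting system, and obtain a subgroup of $F$ with undecidable conjugacy problem. Membership in their subgroup is decidable, and their theorem does not provide finite generation. Our labelled subdivisions of the circle are a variant of their encoding. The group preserving them is essentially an annular diagram group in the sense of Guba and Sapir~\cite{GS97}, and the common-expansion argument in Lemma~\ref{lem:paths} goes back to~\cite[Section~5]{GS99}. We prove directly what we need from these theories. The new point is that on the circle, every generator of the encoded group is realized by a contraction preserving the labels. This lets a finitely generated subgroup perform every derivation in the presentation, while an invariant prevents it from identifying words that are different in the group.

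\section{Preliminaries}\label{sec:prelim}

\paragraph{Permutation groups and wreath products.}
Maps are composed from right to left. A permutation is \emph{supported in} a set $C$ if it fixes every point outside $C$. If a group $G$ acts on a set $X$, it also acts on the free abelian group $\Z[X]$ with basis $(\delta_x)_{x\in X}$. We write $\Z\wr_XG=\Z[X]\rtimes G$, and use additive notation in $\Z[X]$.

\paragraph{Thompson's groups.}
A \emph{standard interval} is an interval $[k2^{-n},(k+1)2^{-n}]\subseteq[0,1]$ with $k,n\in\N$. The group $T$ consists of the orientation-preserving homeomorphisms of the circle $\R/\Z$ that map one finite subdivision into standard intervals onto another, affinely on each interval. The group $F$ is the stabilizer of $0$ in $T$.

Let $\Ca=\{0,1\}^{\N}$. A \emph{cone} is a set $u\Ca$, where $u$ is a finite binary word. A \emph{prefix map} is a bijection $\bigsqcup_i u_i\Ca\to\bigsqcup_i v_i\Ca$ between finite disjoint unions of cones, given by $u_i\xi\mapsto v_i\xi$. The group $V$ consists of the prefix maps $\Ca\to\Ca$. If $u\Ca$ and $v\Ca$ are disjoint, the \emph{swap} $(u\;v)\in V$ exchanges $u\xi$ with $v\xi$ for all $\xi$, and fixes all other points.

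We use the following standard facts~\cite{CFP}. The three groups are finitely generated, and one can pass effectively between words in the generators and the descriptions above. The group $F$ is torsion-free and acts transitively on the dyadic points of $(0,1)$. The stabilizer of such a point is isomorphic to $F\times F$; in particular, $F^3$ embeds in $F$. The group $V$ is simple, and it is generated by finitely many swaps~\cite{BQ}.

\begin{remark}\label{rem:noproduct}
The centralizer of an element $g\in T$ of infinite order has no non-abelian free subgroup. Indeed, $g$ has rational rotation number~\cite{GhS}, so some power $g^n\neq1$ has a fixed point. The boundary of the fixed set of $g^n$ is finite, non-empty, and preserved by the centralizer. So a finite index subgroup of the centralizer is a group of piecewise linear homeomorphisms of an interval, and such groups have no non-abelian free subgroups~\cite{BS}. Hence Mikhailova's product does not embed in $T$.
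\end{remark}

\paragraph{Presentations.}
Our reductions start from the following classical theorems; see~\cite[Chapter~12]{Rot}. For (i), note that Boone's group is an iterated HNN extension of a free group, so it is torsion-free.

\begin{lemma}[Novikov--Boone, Adian--Rabin]\label{lem:classical}
\leavevmode
\begin{enumerate}[nosep,label={\normalfont(\roman*)}]
\item There is a torsion-free finitely presented group with undecidable word problem.
\item It is undecidable whether a finite presentation defines the trivial group.
\end{enumerate}
\end{lemma}

Let $Q$ be a group given by a finite presentation with generating set $A$. Put $S=\{e\}\sqcup A\sqcup\bar A$, where the letter $e$ stands for the identity and $\bar a$ stands for $a^{-1}$. Let $r_1,\ldots,r_m\in S^+$ list the word $e$, the words $a\bar a$ and $\bar aa$ for $a\in A$, and the given non-empty relators. Here $S^+$ is the set of non-empty words. Then
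\[
Q=\Mon\gen{S\mid r_1=1,\ldots,r_m=1}
\]
is a monoid presentation, which we call \emph{standard}. We write $[\alpha]\in Q$ for the value of a word $\alpha\in S^*$. The \emph{rules} of the presentation are the pairs of non-empty words
\[
\mR=\{(r_i,e)\mid 1\le i\le m\}\cup\{(es,s),\,(se,s)\mid s\in S\}.
\]
In the semigroup presented by these rules, $e$ is an identity element and every $r_i$ equals $e$. So this semigroup is $Q$. In other words, two words $\alpha,\beta\in S^+$ have the same value if and only if they are connected by finitely many replacements $\gamma u\eta\leftrightarrow\gamma v\eta$ with $(u,v)\in\mR$ and $\gamma,\eta\in S^*$.

\paragraph{From rewriting words to permuting points.}
Given maps $f_s$ for $s\in S$ and a word $\alpha=s_1\cdots s_k$, we write $f_\alpha=f_{s_1}\cdots f_{s_k}$. All four theorems use the following lemma.

\begin{lemma}\label{lem:rewriting}
Let $C\subseteq\Omega$ be sets, and let $\iota_s\colon C\to C$ be injective maps for $s\in S$. Suppose that
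\begin{enumerate}[nosep,label={\normalfont(\alph*)}]
\item for each $s\in S$, the permutation $f_s\in\Sym(\Omega)$ extends $\iota_s$;
\item for each $(u,v)\in\mR$, the permutation $w_{u,v}\in\Sym(\Omega)$ is supported in $C$, and $w_{u,v}\,\iota_u=\iota_v$.
\end{enumerate}
Let $R$ be the group generated by the elements $f_\gamma w_{u,v}f_\gamma^{-1}$ with $\gamma\in S^*$ and $(u,v)\in\mR$. Then $R$ is supported in $C$ and does not depend on the choice of the extensions $f_s$. If $\alpha,\beta\in S^+$ and $[\alpha]=[\beta]$, there is $\rho\in R$ with $\rho\,\iota_\alpha=\iota_\beta$.
\end{lemma}
\begin{proof}
The element $f_\gamma w_{u,v}f_\gamma^{-1}$ is supported in $\iota_\gamma(C)\subseteq C$, where it equals $\iota_\gamma w_{u,v}\iota_\gamma^{-1}$. This proves the first assertion. For every $\eta\in S^*$ we have
\[
(f_\gamma w_{u,v}f_\gamma^{-1})\,\iota_{\gamma u\eta}=\iota_\gamma\, w_{u,v}\,\iota_u\,\iota_\eta=\iota_{\gamma v\eta}.
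\]
So each replacement is performed by a generator of $R$ or by its inverse. Multiplying these elements along a derivation from $\alpha$ to $\beta$ gives $\rho$.
\end{proof}

\section{Subgroup Membership and subgroups of $T$}\label{sec:T}

\paragraph{Overview.}
We will encode a word problem in the blocks of a permutation group. The next example shows how blocks give rise to a membership problem.

\begin{example}
Let $K$ act on $X$, let $x,y\in X$, and let $H=\gen{K,\delta_y-\delta_x}\le\Z\wr_XK$. Then $\delta_{y'}-\delta_x\in H$ if and only if $x$ and $y'$ are connected in the graph with edges $\{kx,ky\}$, $k\in K$. The components of this graph are the blocks of the finest $K$-invariant partition that joins $x$ to $y$.
\begin{enumerate}[nosep,label=(\arabic*)]
\item If $K=X=\Z$, $x=0$ and $y=d$, the blocks are the residue classes modulo $d$.
\item If $K=X$ is a free group and $x=1$, the blocks are the left cosets of $\gen{y}$.
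\item In general, if $y=fx$, the block of $x$ is its orbit under $\gen{K_x,f}$, where $K_x$ is the stabilizer of $x$.
\end{enumerate}
\end{example}

The first two cases are easy to decide. In the third, $K_x$ need not be finitely generated even when $K$ is. We will make $K_x$ contain the group $R$ of Lemma~\ref{lem:rewriting}, so that the block of $x$ contains $f_\alpha x$ whenever $[\alpha]=1$. The main task is to keep $f_\alpha x$ out of this block when $[\alpha]\ne1$, while preserving a cyclic order. We do this by colouring $X$ with the elements of $Q$. More precisely, we will prove:

\begin{proposition}\label{prop:key}
Let $Q$ be a group with a standard presentation over $S$. There exist a family $X$ of pairwise disjoint standard intervals of the circle, an interval $B\in X$, a finitely generated subgroup $K\le T$ that permutes these intervals by affine maps, elements $f_s\in K$ for $s\in S$, a homomorphism $\varphi\colon K\to Q$ and a map $c\colon X\to Q$, such that:
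\begin{enumerate}[nosep,label={\normalfont(\roman*)}]
\item $c(B)=1$, $\varphi(f_s)=[s]$ for all $s\in S$, and $c(gJ)=\varphi(g)c(J)$ for all $g\in K$ and $J\in X$;
\item for every $\alpha\in S^+$ with $[\alpha]=1$, there is $\rho\in K$ with $\rho B=B$ and $\rho f_eB=f_\alpha B$.
\end{enumerate}
\end{proposition}

In Subsection~\ref{sub:graph} we rewrite the presentation so that it can be used as a subdivision rule. In Subsection~\ref{sub:cells} we subdivide the circle by this rule, and define the group $G\le T$ preserving the subdivision. In Subsection~\ref{sub:colours} we define the colours and construct the elements of $G$ required by Lemma~\ref{lem:rewriting}. These three subsections apply to any finite monoid presentation $\Mon\gen{S\mid r_1=1,\ldots,r_m=1}$ of a group $Q$ with $m\ge1$. In Subsection~\ref{sub:membership} we prove Proposition~\ref{prop:key} and Theorems~\ref{thm:T} and~\ref{thm:dehn}.

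\subsection{A presentation with one relator at each vertex}\label{sub:graph}
An interval of a given type will be subdivided in only one way, so each type can carry only one relator. We therefore spread the relators over the vertices of a graph.

Let $\Gamma$ be the directed graph with vertices $0,1,\ldots,m$, a loop $s$ at $0$ for each $s\in S$, edges $t_i\colon i\to i+1$ for $0\le i<m$, and an edge $t_m\colon m\to0$. Paths are directed and are read from left to right. The empty path at $i$ is denoted by $\varepsilon_i$. The \emph{value} $[\pi]\in Q$ of a path $\pi$ is the value of the word obtained by deleting all letters $t_i$. Put $P_0=P_0'=\varepsilon_0$ and $W_0=t_0t_1\cdots t_m$. For $1\le i\le m$, put
\[
P_i=t_0\cdots t_{i-1},\qquad P_i'=t_i\cdots t_m,\qquad W_i=P_i'\,r_i\,P_i .
\]
For every vertex $i$, the path $W_i$ is a non-empty closed path at $i$ with value $1$.

An \emph{insertion} replaces a path $\pi\pi'$ by $\pi W_i\pi'$, where $i$ is the terminal vertex of $\pi$. Here $\pi$ and $\pi'$ may be empty. A \emph{descendant} of a path is the result of finitely many insertions, possibly none. Insertions preserve endpoints and values.

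\begin{lemma}\label{lem:paths}
Two paths with the same initial vertex, terminal vertex and value have a common descendant.
\end{lemma}
\begin{proof}
Write $\pi\sim\pi'$ if $\pi$ and $\pi'$ have a common descendant. Two insertions at the same position of a path coincide, and two insertions at different positions commute. Thus, if two paths are each obtained from $\pi$ by at most one insertion, they can be made equal by at most one further insertion in each. By induction on the numbers of insertions, any two descendants of $\pi$ have a common descendant. It follows that $\sim$ is transitive. It is therefore an equivalence relation, and it is clearly compatible with concatenation.

By definition $W_i\sim\varepsilon_i$. For $1\le i\le m$ we have $P_iP_i'=W_0$, and hence
\begin{align}
P_i'P_i&\sim P_i'P_iW_i=P_i'W_0r_iP_i\sim P_i'r_iP_i=W_i\sim\varepsilon_i,\label{eq:inverse}\\
r_i&\sim W_0r_iW_0=P_iW_iP_i'\sim P_iP_i'=W_0\sim\varepsilon_0.\label{eq:relator}
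\end{align}
Let $\pi$ be a path from $i$ to $j$, and let $\alpha\in S^*$ be obtained from $\pi$ by deleting the letters $t_0,\ldots,t_m$. The closed path $P_i\pi P_j'$ at $0$ is a concatenation of letters of $S$ and copies of $W_0$, so it is equivalent to $\alpha$. By~\eqref{eq:inverse},
\[
\pi\sim P_i'\,(P_i\pi P_j')\,P_j\sim P_i'\,\alpha\,P_j.
\]
By~\eqref{eq:relator}, two words of $S^*$ with the same value are equivalent. So the class of $\pi$ depends only on $i$, $j$ and $[\pi]$.
\end{proof}

\subsection{Cells, gaps and cellular maps}\label{sub:cells}
To \emph{split} a standard interval into $n\ge2$ pieces is to cut it, from left to right, into intervals of relative lengths $2^{-1},2^{-2},\ldots,2^{-(n-1)},2^{-(n-1)}$. These are again standard intervals.

We define two kinds of standard intervals. A \emph{cell} has a \emph{type}, which is a vertex of $\Gamma$. A \emph{gap} $J$ has a \emph{label} $\lambda(J)$, which is an edge of $\Gamma$. In the displays below, $\boxed{i}$ denotes a cell of type $i$, and an edge denotes a gap with that label. The \emph{initial subdivision} of the circle splits $[0,1]$ into the $2m+2$ pieces
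\[
\boxed{0}\;\;t_0\;\;\boxed{1}\;\;t_1\;\;\cdots\;\;\boxed{m}\;\;t_m .
\]
Let $W_i=d_1\cdots d_n$ visit the vertices $i=i_0,i_1,\ldots,i_n=i$. To \emph{expand} a cell of type $i$ is to split it into the $2n+1$ pieces
\[
\boxed{i_0}\;\;d_1\;\;\boxed{i_1}\;\;d_2\;\;\cdots\;\;d_n\;\;\boxed{i_n}.
\]
Gaps are never split. A \emph{subdivision} is obtained from the initial one by finitely many expansions. Let $X$ be the set of gaps that occur in some subdivision.

The cells and gaps form a forest under inclusion. Hence any two subdivisions have a common refinement, and any finite family of cells and gaps that has disjoint interiors and covers the circle is a subdivision. In a subdivision, cells and gaps alternate, and a gap labelled by an edge $i\to j$ lies between a cell of type $i$ and a cell of type $j$. In particular, the gaps in $X$ are pairwise disjoint.

For $J,J'\in X$, the \emph{segment} $\seg(J,J')$ is the closed arc that runs in the positive direction from the right endpoint of $J$ to the left endpoint of $J'$. We allow $J=J'$. In a subdivision containing $J$ and $J'$, the labels of the gaps inside this arc spell a path in $\Gamma$. It leads from the terminal vertex of $\lambda(J)$ to the initial vertex of $\lambda(J')$. Expansions of cells in the arc correspond exactly to insertions in this path. So the value of the path does not depend on the subdivision, and we denote it by $[\seg(J,J')]$.

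An orientation-preserving homeomorphism between two segments, or of the circle, is \emph{cellular} if there are two subdivisions such that it maps the pieces of the first in its domain affinely onto the pieces of the second in its range, sending cells to cells of the same type and gaps to gaps with the same label. The increasing affine map between two cells of the same type carries the expansion of one to the expansion of the other. So either subdivision can be replaced by any refinement, provided the other is refined accordingly. It follows that cellular maps are closed under composition and inversion, and that they map every gap in their domain affinely onto a gap with the same label. We let
\[
G\le T
\]
be the group of cellular homeomorphisms of the circle.

\begin{lemma}\label{lem:segments}
Let $J_1,J_1',J_2,J_2'\in X$ satisfy $\lambda(J_1)=\lambda(J_2)$, $\lambda(J_1')=\lambda(J_2')$ and $[\seg(J_1,J_1')]=[\seg(J_2,J_2')]$. Then there is a cellular map $\seg(J_1,J_1')\to\seg(J_2,J_2')$.
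\end{lemma}
\begin{proof}
The two segments spell paths with the same endpoints and value. By Lemma~\ref{lem:paths}, we can expand cells in each segment until both spell the same path. The two sequences of pieces then have the same types and labels. Map each piece of the first sequence affinely onto the corresponding piece of the second.
\end{proof}

\subsection{Colours, contractions and local elements}\label{sub:colours}
Let $C=[0,\frac12]$ be the first cell of the initial subdivision, and let $C^\circ$ be its interior. Let $B$ be the gap that ends at $0$, and let $B'$ be the gap that starts at $\frac12$. Thus $\lambda(B)=t_m$, $\lambda(B')=t_0$ and $C=\seg(B,B')$. The \emph{colour} of a gap $J$ is
\[
c(J)=[\seg(B,J)]\in Q.
\]
We have $c(B)=c(B')=1$. In any subdivision, the path read once around the circle from $0$ is a descendant of $W_0$, so it has value $1$. Therefore
\begin{equation}\label{eq:colour}
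c(J')=c(J)\,[\lambda(J)]\,[\seg(J,J')]\qquad\text{for all }J,J'\in X,
\end{equation}
whether or not the segment passes through $0$.

\begin{lemma}\label{lem:phi}
There is a homomorphism $\varphi\colon G\to Q$ such that $c(gJ)=\varphi(g)c(J)$ for all $g\in G$ and $J\in X$.
\end{lemma}
\begin{proof}
An element $g\in G$ preserves the labels of gaps and the values of segments. By~\eqref{eq:colour}, we get $c(gJ)^{-1}c(gJ')=c(J)^{-1}c(J')$ for all $J,J'$. So $\varphi(g)=c(gJ)c(J)^{-1}$ does not depend on $J$. Finally, $c(ghJ)=\varphi(g)\varphi(h)c(J)$ shows that $\varphi$ is a homomorphism.
\end{proof}

The next two lemmas provide the two kinds of permutations in Lemma~\ref{lem:rewriting}.

\begin{lemma}\label{lem:contraction}
For every $q\in Q$ there is $f\in G$ with $\varphi(f)=q$ and $f(C)\subseteq C^\circ$.
\end{lemma}
\begin{proof}
Choose $\alpha,\beta\in S^*$ with $[\alpha]=q$ and $[\beta]=q^{-1}$. By Lemma~\ref{lem:paths}, the paths $\varepsilon_0$ and $\alpha W_0W_0\beta$ have a common descendant. Expand $C$ so that it spells this descendant. Let $J,J'\subseteq C$ be the gaps that correspond to the two middle letters $t_m,t_0$ of the factor $W_0W_0$. Insertions do not change the value of the subpath before $J$, nor that of the subpath between $J$ and $J'$. Hence $c(J)=c(J')=q$.

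By~\eqref{eq:colour}, the four segments $\seg(B,B')$, $\seg(B',B)$, $\seg(J,J')$ and $\seg(J',J)$ all have value $1$. Lemma~\ref{lem:segments} gives cellular maps
\[
\seg(B,B')\to\seg(J,J')\qquad\text{and}\qquad\seg(B',B)\to\seg(J',J).
\]
Together with the affine maps $B\to J$ and $B'\to J'$, they define an element $f\in G$. We have $f(C)=\seg(J,J')\subseteq C^\circ$ and $\varphi(f)=c(J)c(B)^{-1}=q$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $g\in G$ with $\varphi(g)=1$, and let $I$ be a segment such that $I$ and $g(I)$ lie in $C^\circ$. Then there is $w\in G$ that is supported in $C$ and agrees with $g$ on $I$.
\end{lemma}
\begin{proof}
Write $I=\seg(J,J')$. The gaps $J,J',gJ,gJ'$ meet $C^\circ$, so they lie in $C$. Thus $C$ is the union of the five consecutive arcs
\[
\seg(B,J),\quad J,\quad I,\quad J',\quad\seg(J',B'),
\]
and there is a similar decomposition for $g(I)$. Since $\varphi(g)=1$, we have $c(gJ)=c(J)$ and $c(gJ')=c(J')$. By~\eqref{eq:colour} and Lemma~\ref{lem:segments}, there are cellular maps
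\[
\seg(B,J)\to\seg(B,gJ)\qquad\text{and}\qquad\seg(J',B')\to\seg(gJ',B').
\]
Let $w$ be given by these two maps, by $g$ on $J\cup I\cup J'$, and by the identity outside $C$.
\end{proof}

\subsection{Membership, conjugacy and isomorphism}\label{sub:membership}
From now on the presentation of $Q$ is standard.

\begin{proof}[Proof of Proposition~\ref{prop:key}]
For each $s\in S$, Lemma~\ref{lem:contraction} gives $f_s\in G$ with $\varphi(f_s)=[s]$ and $f_s(C)\subseteq C^\circ$. Let $\iota_s\colon C\to C$ be its restriction.

Let $(u,v)\in\mR$. As $u$ and $v$ are non-empty, the segments $f_u(C)$ and $f_v(C)$ lie in $C^\circ$. Moreover $\varphi(f_vf_u^{-1})=[v][u]^{-1}=1$. By Lemma~\ref{lem:local}, there is $w_{u,v}\in G$ that is supported in $C$ and agrees with $f_vf_u^{-1}$ on $f_u(C)$. This means that $w_{u,v}\iota_u=\iota_v$. Define
\[
K=\gen{\,f_s,\ w_{u,v}\ \middle|\ s\in S,\ (u,v)\in\mR\,}\le G.
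\]
Property (i) follows from Lemma~\ref{lem:phi}.

For (ii), let $[\alpha]=1=[e]$. Lemma~\ref{lem:rewriting} gives $\rho\in K$, supported in $C$, with $\rho\iota_e=\iota_\alpha$. The interior of $B$ lies outside $C$, so $\rho B=B$. The right endpoint of $B$ is $0\in C$. Hence the gaps $\rho f_eB$ and $f_\alpha B$ have the same right endpoint $\rho\iota_e(0)=\iota_\alpha(0)$, and they are equal.
\end{proof}

We now place a lamp in each gap. Fix a non-trivial element $z\in F$. For $J\in X$, let $z_J\in T$ be the affinely rescaled copy of $z$ on $J$, extended by the identity. These elements have infinite order and disjoint supports, so they form a basis of a free abelian group. An element $g\in K$ is affine on each gap. Hence $gz_Jg^{-1}=z_{gJ}$, and no non-trivial product of the $z_J$ lies in $K$. Identifying $z_J$ with $\delta_J$, we obtain
\[
\Z\wr_XK\le T.
\]
By Proposition~\ref{prop:key}(i), the assignments $\delta_J\mapsto\delta_{c(J)}$ and $g\mapsto\varphi(g)$ define a homomorphism
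\[
\Phi\colon\Z\wr_XK\longrightarrow\Z[Q]\rtimes Q.
\]
For $\alpha\in S^+$, let
\[
y_\alpha=f_\alpha z_Bf_\alpha^{-1}z_B^{-1}=\delta_{f_\alpha B}-\delta_B .
\]
For fixed $Q$, this element of $T$ is computable from $\alpha$. The two parts of Proposition~\ref{prop:key} give
\begin{gather}
\Phi(y_\alpha)=\delta_{[\alpha]}-\delta_1,\label{eq:image}\\
[\alpha]=1\ \Longrightarrow\ y_\alpha=\rho\,y_e\,\rho^{-1}\ \text{ for some }\rho\in K.\label{eq:conjugate}
\end{gather}
For the rest of this subsection, let $Q$ be the group from Lemma~\ref{lem:classical}(i), and put
\[
H=\gen{K,\,y_e}\le T.
\]

\begin{proof}[Proof of Theorem~\ref{thm:T}]
If $[\alpha]=1$, then $y_\alpha\in H$ by~\eqref{eq:conjugate}. Conversely, $\Phi(y_e)$ is trivial by~\eqref{eq:image}, so $\Phi(H)$ lies in the factor $Q$ of $\Z[Q]\rtimes Q$. If $y_\alpha\in H$, it follows that $\delta_{[\alpha]}-\delta_1=0$, that is, $[\alpha]=1$. Thus the word problem of $Q$ reduces to membership in $H$.
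\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dehn}]
(i) The finitely generated group $\gen{K,z_B}$ contains every $y_\alpha$, as an explicit word in its generators. If $[\alpha]=1$, then $y_\alpha$ is conjugate to $y_e$ in this group by~\eqref{eq:conjugate}. Otherwise it is not, because $y_e\in\ker\Phi$ and $y_\alpha\notin\ker\Phi$.

(ii) We show that $H_\alpha=\gen{H,y_\alpha}$ is isomorphic to $H$ if and only if $[\alpha]=1$. If $[\alpha]=1$, the two groups are equal. Suppose that $q=[\alpha]\neq1$, and let $d$ be the torsion-free rank of the abelianization of $K$.

In $\Z[X]$ we have $y_{ee}=f_e\cdot y_e+y_e$. Both $y_{ee}$ and $f_e\cdot y_e$ are conjugate to $y_e$ in $H$, the first by~\eqref{eq:conjugate}. So $y_e$ vanishes in the abelianization of $H$, which therefore has rank at most $d$.

On the other hand, $H_\alpha=M\rtimes K$, where $M$ is the $K$-submodule of $\Z[X]$ generated by $y_e$ and $y_\alpha$. Regard $\Z[Q]$ as the group ring. By~\eqref{eq:image}, $\Phi(M)=\Z[Q](q-1)$. Since $Q$ is torsion-free, $q$ has infinite order, so right multiplication by $q-1$ is injective on $\Z[Q]$. For $x\in M$, write $\Phi(x)=a(q-1)$, and let $\chi(x)$ be the sum of the coefficients of $a$. Then $\chi\colon M\to\Z$ is a $K$-invariant homomorphism with $\chi(y_\alpha)=1$. Hence $H_\alpha$ maps onto $\Z\times K$, and its abelianization has rank at least $d+1$.
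\end{proof}

\begin{remark}\label{rem:F}
Proposition~\ref{prop:key} has no analogue in $F$ unless $Q$ is abelian. Indeed, suppose that $K\le F$ satisfies property (i), and let $p$ be the infimum of the union of the intervals $gB$, $g\in K$. Then $K$ fixes $p$, so every commutator in $K$ is the identity on a right neighbourhood of $p$. Such a commutator stabilizes one of the intervals $gB$, and hence lies in $\ker\varphi$.
\end{remark}

\section{Coset Intersection in $F$ and Generation in $V$}

\subsection{Products of two subgroups of $F$}
By Remark~\ref{rem:F}, the contractions $f_s$ cannot be chosen in $F$. They can be, however, if we forget part of the labels. We forget in two complementary ways, and recover the colours in the intersection of the two resulting groups.

\begin{proof}[Proof of Theorem~\ref{thm:F}]
Let $Q$ be the group from Lemma~\ref{lem:classical}(i), with a standard presentation, and keep the notation of Section~\ref{sec:T}. Define maps $\ell_+\colon S\to\{e\}\cup A$ and $\ell_-\colon S\to\{e\}\cup\bar A$ as follows: $\ell_+$ sends every letter of $\bar A$ to $e$, $\ell_-$ sends every letter of $A$ to $e$, and the other letters are unchanged. The monoids
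\[
\Mon\gen{\ell_\pm(S)\mid \ell_\pm(r_1)=1,\ldots,\ell_\pm(r_m)=1}
\]
are both trivial, since $e$ and the words $a\bar a$ are among the $r_i$.

Apply Subsections~\ref{sub:graph}--\ref{sub:colours} to these two presentations, and let $G_+$ and $G_-$ be the groups of cellular homeomorphisms. The relators have the same lengths as before. So the cells, their types and the gaps are unchanged, and each label $s\in S$ is replaced by $\ell_\pm(s)$. A letter $s$ is determined by the pair $(\ell_+(s),\ell_-(s))$. Therefore
\begin{equation}\label{eq:intersection}
G_+\cap G_-=G.
\end{equation}

Let $I=f_e(C)$. For $s\in S$, the element $f_ef_sf_e^{-1}\in G\le G_\pm$ maps the segment $I\subseteq C^\circ$ into itself. The colours for $G_\pm$ lie in the trivial group, so Lemma~\ref{lem:local} applies. It gives $f_s^\pm\in G_\pm$ that is supported in $C$ and agrees with $f_ef_sf_e^{-1}$ on $I$. Put
\[
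K_\pm=\gen{\,f_s^\pm,\ f_ew_{u,v}f_e^{-1}\ \middle|\ s\in S,\ (u,v)\in\mR\,}\le G_\pm.
\]
Both groups are supported in $C$, so they fix $0$ and lie in $F$. For $\alpha\in S^+$, let $x_\alpha=f_{e\alpha}(0)$. This is a dyadic point of $(0,1)$, and it is the right endpoint of the gap $f_{e\alpha}B$.

\medskip
\noindent\textbf{Claim.} We have $[\alpha]=1$ if and only if some $\rho\in K_+\cap K_-$ maps $x_e$ to $x_\alpha$.

\smallskip
\noindent$\triangleright$ Apply Lemma~\ref{lem:rewriting} to the set $I$, the maps $\iota_s'=f_e\iota_sf_e^{-1}\colon I\to I$ and the permutations $f_ew_{u,v}f_e^{-1}$. Both $f_s^+$ and $f_s^-$ extend $\iota_s'$. The group $R$ does not depend on the extensions, so it lies in $K_+\cap K_-$. If $[\alpha]=1$, some $\rho\in R$ satisfies $\rho\iota_e'=\iota_\alpha'$. Evaluating at $f_e(0)$ gives $\rho(x_e)=x_\alpha$.

Conversely, suppose that $\rho\in K_+\cap K_-$ maps $x_e$ to $x_\alpha$. By~\eqref{eq:intersection}, $\rho\in G$. Since $\rho B=B$, we have $\varphi(\rho)=1$. Moreover $\rho$ maps the gap $f_{ee}B$, of colour $1$, to the gap $f_{e\alpha}B$, of colour $[\alpha]$. Hence $[\alpha]=1$.\hfill$\triangleleft$
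\medskip

Let $P\cong F\times F$ be the stabilizer of $x_e$ in $F$. Given $\alpha$, compute $g_\alpha\in F$ with $g_\alpha(x_e)=x_\alpha$. By the claim, $[\alpha]=1$ if and only if $K_+\cap K_-\cap g_\alpha P\ne\emptyset$. Consider the finitely generated subgroups
\[
H_1=\{(g,g,g)\mid g\in F\}\qquad\text{and}\qquad H_2=K_+\times K_-\times P
\]
of $F^3$. The last condition says that $H_1$ meets $(1,1,g_\alpha)H_2$, or equivalently that $(1,1,g_\alpha)\in H_1H_2$. We conclude by embedding $F^3$ in $F$.
\end{proof}

\subsection{Generating sets of $V$}
We now let the standard presentation of $Q$ vary. We will compute from it a finite set that generates $V$ exactly when $Q$ is trivial. For this we need a colouring of $\Ca$ that imposes no constraint at all when $Q=\{1\}$.

Let $L$ be the free group on $A$. We read words over $S$ as elements of $L$, and write $x\mapsto[x]$ for the projection $L\to Q$. Enumerate $S=\{s_0,\ldots,s_{n-1}\}$ with $s_0=e$, and put $s_i=e$ for $i\ge n$. Let $D\subseteq\Ca$ be the set of sequences that are eventually $0$. It is dense and is preserved by prefix replacements. Every $\xi\in D$ factors uniquely as $1^{i_1}0\,1^{i_2}0\cdots$, with almost all exponents equal to $0$. Its \emph{colour} is
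\[
c(\xi)=s_{i_1}s_{i_2}\cdots\in L.
\]
Call a binary word $u$ \emph{closed} if it is empty or ends in $0$, and put $c(u)=c(u000\cdots)$. For closed $u$, $j\ge n$ and $\xi\in D$, we have
\begin{equation}\label{eq:closed}
c(u\xi)=c(u)\,c(\xi)\qquad\text{and}\qquad c(1^j\xi)=c(1^n\xi).
\end{equation}
A prefix map $g$ has \emph{weight} $x\in L$ if $c(g\xi)=x\,c(\xi)$ for every $\xi\in D$ in its domain. Weights multiply under composition.

\begin{lemma}\label{lem:weight}
If $u,v,p$ are binary words and $|p|=n$, then the map $up\xi\mapsto vp\xi$ has a weight, and this weight is computable. Consequently, it is decidable whether a given prefix map has a given weight.
\end{lemma}
\begin{proof}
If $p=p'0p''$, then~\eqref{eq:closed} shows that the weight is $c(vp'0)c(up'0)^{-1}$. Otherwise $p=1^n$, and the weight is $c(v')c(u')^{-1}$, where $u'$ and $v'$ are the longest closed prefixes of $u$ and $v$. Every prefix map splits into finitely many maps of this form, and equality in $L$ is decidable.
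\end{proof}

The next lemma takes the place of Lemma~\ref{lem:segments}.

\begin{lemma}\label{lem:clopen}
Given non-empty clopen sets $U,U'\subseteq\Ca$ and $x\in L$, one can compute a prefix map $U\to U'$ of weight $x$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:weight}, we can search for such a map, so it suffices to prove that one exists. Write $(x,U)$ for a copy of $U$ in which each $\xi\in D\cap U$ has colour $x\,c(\xi)$. Consider non-empty finite disjoint unions of such copies. Call two of them isomorphic if there is a colour-preserving bijection between them given by finitely many prefix replacements. The isomorphism classes form a commutative semigroup under disjoint union. We must show that $(x,U)$ and $(1,U')$ have the same class.

Let $E_x$ and $Z_x$ be the classes of $(x,\Ca)$ and $(x,1^n\Ca)$. By~\eqref{eq:closed}, if $u$ is closed and $j\ge n$, then $(x,u\Ca)$ has class $E_{xc(u)}$ and $(x,u1^j\Ca)$ has class $Z_{xc(u)}$. The decompositions
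\[
\Ca=\bigsqcup_{i<n}1^i0\,\Ca\ \sqcup\ 1^n\Ca\qquad\text{and}\qquad 1^n\Ca=1^n0\,\Ca\sqcup1^{n+1}\Ca
\]
therefore give
\begin{equation}\label{eq:semigroup}
E_x=\sum_{s\in S}E_{xs}+Z_x\qquad\text{and}\qquad Z_x=E_x+Z_x.
\end{equation}
Adding $E_x$ to the first equation and using the second gives $E_x+E_x=E_x$. Thus $E_{xs}$ is an idempotent summand of $E_x$, and so $E_x+E_{xs}=E_x$. The inverse of $s$ is also a letter of $S$, so likewise $E_{xs}+E_x=E_{xs}$. Hence all the $E_x$ are equal to a single idempotent $E$. Now~\eqref{eq:semigroup} gives $E=E+Z_x=Z_x$.

Any cone $v\Ca$ is the disjoint union of the cones $v1^i0\,\Ca$ for $i<n$ and the cone $v1^n\Ca$. So the class of any $(x,U)$ is a non-empty sum of classes of the form $E_y$ or $Z_y$, and it equals $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:V}]
Let $V_Q$ be the set of $g\in V$ for which $[c(g\xi)c(\xi)^{-1}]\in Q$ does not depend on $\xi\in D$, and let $\varphi(g)$ be this common value. Then $V_Q$ is a subgroup of $V$, and $\varphi\colon V_Q\to Q$ is a homomorphism.

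Let $C=0\,\Ca$. For $i<n$, define $\iota_{s_i}\colon C\to C$ by $0\xi\mapsto01^i0\xi$. For $\alpha\in S^+$, the map $\iota_\alpha$ has weight $\alpha$, and its image is a cone strictly contained in $C$. Let $B=1^n0\,\Ca$, which is disjoint from $C$. The map $\kappa\colon B\to C$, $1^n0\xi\mapsto0\xi$, has weight $1$. Let $\tau_\alpha\in V$ be the swap that exchanges $B$ and $\iota_\alpha(C)$. On $B$ it equals $\iota_\alpha\kappa$, and so has weight $\alpha$. Using Lemma~\ref{lem:clopen}, we compute the following elements of $V_Q$.
\begin{enumerate}[label=(\arabic*)]
\item For $s\in S$, let $f_s$ be the extension of $\iota_s$ by a map $\Ca\setminus C\to\Ca\setminus\iota_s(C)$ of weight $s$. Then $\varphi(f_s)=[s]$.
\item For $(u,v)\in\mR$, let $w_{u,v}$ be given by $\iota_v\iota_u^{-1}$ on $\iota_u(C)$, by a map $C\setminus\iota_u(C)\to C\setminus\iota_v(C)$ of weight $1$, and by the identity outside $C$. It lies in $V_Q$ because $[vu^{-1}]=1$.
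\item The swap $\tau_e$, which has weight $1$.
\item Take a fixed finite set of swaps generating $V$, and replace each $(u\;v)$ by the swaps $(up\;vp)$ with $|p|=n$, whose product is $(u\;v)$. This gives a finite generating set $\Sigma$ of $V$. Let $\sigma=(up\;vp)\in\Sigma$ and $U=up\,\Ca$. By Lemma~\ref{lem:weight}, the restriction of $\sigma$ to $U$ has a weight; represent it by a word $\alpha=\alpha(\sigma)\in S^+$. Choose a map $h\colon B\to U$ of weight $1$. Then $\sigma h\tau_\alpha\colon\tau_\alpha(B)\to\sigma(U)$ has weight $\alpha\alpha^{-1}=1$. The complements of $B\cup\tau_\alpha(B)$ and of $U\cup\sigma(U)$ are non-empty, so there is also a map of weight $1$ from the first complement to the second. These three maps define an element $h_\sigma\in V_Q$, and by construction
\[
h_\sigma\,\tau_{\alpha(\sigma)}\,h_\sigma^{-1}=\sigma .
\]
\end{enumerate}
Let $H\le V_Q$ be generated by the finitely many elements $f_s$, $w_{u,v}$, $\tau_e$ and $h_\sigma$.

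Suppose that $Q$ is trivial. For every $\alpha\in S^+$, Lemma~\ref{lem:rewriting} gives $\rho\in H$ that fixes $B$ pointwise and satisfies $\rho\iota_e=\iota_\alpha$. Then $\tau_\alpha=\rho\tau_e\rho^{-1}\in H$. By (4), $H$ contains $\Sigma$. So $H=V$, and $H$ is simple.

Suppose that $Q$ is not trivial. Then $\varphi$ maps $H$ onto $Q$, and its kernel contains $\tau_e\ne1$. So $H$ is not simple, and in particular $H\ne V$.

The generators of $H$ were computed from the presentation of $Q$, so both statements of the theorem follow from Lemma~\ref{lem:classical}(ii).
\end{proof}

\end{document}
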